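\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\e}{\varepsilon}
\newcommand{\hO}{\widehat\Omega}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Multiply connected curved membranes]{Maximizing the second eigenvalue of multiply connected curved membranes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Szeg\H{o}--Weinberger inequality, Cartan--Hadamard manifold, curvature bound, Neumann and Robin eigenvalues, slit mapping}
\subjclass[2020]{Primary 35P15. Secondary 30C20, 58J50}

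\begin{abstract}
The geodesic disk of constant curvature $K\le 0$ is shown to maximize the second Neumann eigenvalue among all domains of given area, with any number of holes, in simply connected surfaces of curvature at most $K$. In nonpositive curvature this unites Bandle's inequality (variable curvature, no holes) with the two-dimensional inequalities of Weinberger and Chavel (constant curvature, holes allowed). The theorem extends to an interval of negative Robin parameters and, under an area restriction, to $K>0$. For $K\le0$, two equal disks give the sharp bound on the third eigenvalue.

The phenomenon is confined to dimension two. In every dimension $n\ge3$, convex domains of given volume in Cartan--Hadamard manifolds of curvature at most $K$ can have arbitrarily large second Neumann eigenvalue.
\end{abstract}

\maketitle

\section{\bf Introduction}

Does an upper bound on curvature keep the second frequency of a free membrane below that of the constant curvature ball with the same volume? Two partial answers are classical. Bandle \cite{B72}, following Szeg\H{o} \cite{S54}, allows the curvature to vary but needs a simply connected two-dimensional membrane. Weinberger \cite{W56} and Chavel \cite{C80} allow any topology and dimension but need constant curvature.

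The natural common setting is an arbitrary domain in a Cartan--Hadamard manifold, that is, in a complete simply connected manifold of nonpositive sectional curvature. This paper settles the question there. The answer is yes in dimension two, whatever the connectivity of the domain. In every higher dimension the answer is no, and the eigenvalue is not even bounded.

\subsection*{The main theorems}
Let $\Sigma$ be a simply connected planar domain with a smooth metric $\omega\,|dz|^2$, whose curvature is $-(\Delta\log\omega)/2\omega$. The metric need not be complete. By uniformization, every noncompact simply connected Riemannian surface has this form.

A \emph{membrane} in $\Sigma$ is a connected Lipschitz open set $\Omega$ with compact closure in $\Sigma$. It is bounded by finitely many disjoint Jordan curves. The outer curve encloses a Jordan domain $\hO\subset\Sigma$, which is $\Omega$ with its holes filled in. With $dA$ and $ds$ denoting Euclidean area and arclength, the area and \emph{outer length} of the membrane are
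\[
|\Omega|=\int_\Omega\omega\,dA,\qquad L_\Omega=\int_{\partial\hO}\sqrt\omega\,ds .
\]
The Robin eigenvalues $\lambda_1(\Omega,\alpha)<\lambda_2(\Omega,\alpha)\le\lambda_3(\Omega,\alpha)\le\cdots$ with parameter $\alpha\in\R$ are the minimax values on $H^1(\Omega)$ of
\[
\frac{\int_\Omega|\nabla u|^2\,dA+\alpha\int_{\partial\Omega}|u|^2\sqrt\omega\,ds}{\int_\Omega|u|^2\,\omega\,dA}.
\]
The boundary condition acts on every boundary curve. The Neumann problem is the case $\alpha=0$, where $\lambda_2$ is the first positive eigenvalue. The same notation is used for Laplace--Beltrami eigenvalues in higher dimensions.

Write $D_K(m)$ for the geodesic disk of area $m$ in the complete simply connected surface of constant curvature $K$. Its perimeter is
\[
L_K(m)=\sqrt{m(4\pi-Km)} .
\]

\begin{theorem}[The disk maximizes the second eigenvalue, in every connectivity]\label{th:second}
Suppose $\Sigma$ has curvature $\le K$ and $\Omega$ is a membrane in $\Sigma$ of area $m$. Assume
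\begin{equation}\label{eq:hyp}
K\big(|\Omega|+|\hO|\big)\le4\pi ,
\end{equation}
which is no restriction when $K\le0$. If $-2\pi\le\beta\le0$ then
\[
\lambda_2(\Omega,\beta/L_\Omega)\le\lambda_2\big(D_K(m),\beta/L_K(m)\big).
\]
For $\beta>-2\pi$, equality occurs exactly when $\Omega$ is isometric to $D_K(m)$. In the Neumann case one has further that
\[
\frac1{\lambda_2(\Omega,0)}+\frac1{\lambda_3(\Omega,0)}\ge\frac2{\lambda_2(D_K(m),0)} .
\]
\end{theorem}

\begin{corollary}[Unscaled Robin parameter]\label{co:fixed}
For $\Omega$ as in Theorem~\ref{th:second} and $-2\pi/L_K(m)\le\alpha\le0$, one has $\lambda_2(\Omega,\alpha)\le\lambda_2(D_K(m),\alpha)$.
\end{corollary}

The curvature bound is needed in the holes as well as on the membrane. For example, a flat cylinder of circumference $2\pi$ and height $\pi$ has $\lambda_2(\Omega,0)|\Omega|=2\pi^2$, whereas the Euclidean disk gives about $10.65$.

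\begin{theorem}[Two disks bound the third eigenvalue, in every connectivity]\label{th:third}
Suppose $\Sigma$ has curvature $\le K\le0$ and $\Omega$ is a membrane in $\Sigma$ of area $2m$. If $-2\pi\le\beta\le0$ then
\[
\lambda_3(\Omega,2\beta/L_\Omega)\le\lambda_2\big(D_K(m),\beta/L_K(m)\big),
\]
with strict inequality when $\beta>-2\pi$.
\end{theorem}

The right side is the third eigenvalue of two disjoint copies of $D_K(m)$. It cannot be lowered, since simply connected domains of constant curvature already approach it \cite[Theorem 1.1]{WW26}.

\begin{theorem}[No upper bound in dimensions three and higher]\label{th:high}
Let $K\le0$, $V>0$ and $\Lambda>0$. Suppose either
\begin{itemize}
\item[(a)] $n\ge3$ and $\alpha\ge0$, or
\item[(b)] $n\ge4$ and $\alpha\in\R$.
\end{itemize}
Then some $n$-dimensional Cartan--Hadamard manifold with sectional curvature $\le K$ contains a bounded Lipschitz domain $\Omega$, homeomorphic to a ball, such that
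\[
\operatorname{vol}\Omega=V\qquad\text{and}\qquad\lambda_2(\Omega,\alpha)>\Lambda .
\]
In case \textup{(a)} the domain can be taken convex.
\end{theorem}

Positivity of $\lambda_2(\Omega,\alpha)$ forces the first positive Steklov eigenvalue to exceed $-\alpha$. Thus by case (b), that eigenvalue too is unbounded at fixed volume when $n\ge4$.

Theorems~\ref{th:second} and \ref{th:third} are proved in Section~\ref{sec:proof}, and Theorem~\ref{th:high} in Section~\ref{sec:high}. The two-dimensional proof replaces the Riemann map in Szeg\H{o}'s method by a map onto a disk with concentric circular slits. Almost every level curve of its modulus is closed and avoids the holes, so the isoperimetric inequality of the ambient surface applies to it. The difficulty is orthogonality. Szeg\H{o} achieves it by moving the zero of the map around a disk, while here the zero ranges over a domain with holes. The key step is to let the zero pass into the holes, where the slit disk becomes a slit annulus. The enlarged family is continuous and is once more parametrized by a disk.

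\subsection*{Open problems}

\subsubsection*{Problem 1 --- positive curvature}
On the round unit sphere, the Neumann inequality is now known for all domains of area at most $2\pi$ \cite{X1,X2}, including some that violate \eqref{eq:hyp}. Does it hold for all domains of area at most $2\pi$ in complete surfaces with curvature $\le1$ and injectivity radius $\ge\pi$?

\subsubsection*{Problem 2 --- dimension three}
Theorem~\ref{th:high} leaves open the case $n=3$, $\alpha<0$. In particular, does the Euclidean ball maximize the first positive Steklov eigenvalue among domains of given volume in Cartan--Hadamard $3$-manifolds?

\subsection*{Prior work on simply connected membranes}
Szeg\H{o} \cite{S54} treated planar domains, and Bandle \cite{B72,B80} treated surfaces with $K|\Omega|\le2\pi$, which is exactly condition \eqref{eq:hyp} when there are no holes. Langford and Laugesen \cite{LL23} went beyond the hemisphere, and Provenzano and Savo \cite{PS26} reached the full range of areas by working with level curves of the Green function. Robin versions are due to Freitas and Laugesen \cite{FL20} in the plane and to Langford and Laugesen \cite{LL25} under a curvature bound. The last paper is the starting point for this one. We take the transplantation and center of mass ideas from Szeg\H{o}, the area comparison from Bandle, and the description of the model eigenfunction from \cite{LL25}.

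\subsection*{Prior work on domains of arbitrary topology}
Weinberger's method \cite{W56} applies in Euclidean and hyperbolic space \cite{C80}, inside a hemisphere \cite{AB95}, and outside a spherical cap having the same volume as the domain \cite{BMN}. In dimension two, all these cases satisfy \eqref{eq:hyp}. Negative Robin parameters are handled in constant curvature by Freitas and Laugesen \cite{FL21} and Li, Wang and Wu \cite{LWW}, and for reciprocal sums in space forms see You and Zhang \cite{YZ26}. Large spherical domains with holes can violate the inequality \cite{BLMN,PS26}, so some restriction is necessary when $K>0$.

The closest earlier result we know for arbitrary domains in variable curvature is by K.~Wang \cite{W19}. He proves the Neumann inequality in Cartan--Hadamard manifolds up to a factor that depends on the diameter of the domain and a lower bound for the Ricci curvature. Theorem~\ref{th:second} replaces that factor by $1$ in dimension two. Theorem~\ref{th:high} shows that in higher dimensions it cannot be replaced by any function of $n$, $K$ and the volume.

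\subsection*{Prior work on the third eigenvalue}
The two-disk bound for simply connected planar domains is due to Girouard, Nadirashvili and Polterovich \cite{GNP09}, with a Robin extension by Girouard and Laugesen \cite{GL21}. Liu, Long and Zou \cite{LLZ26} and X.~Wang and Z.~Wang \cite{WW26} obtained the Neumann and Robin bounds on simply connected surfaces under a curvature bound. They use Green functions with two poles, and we adopt that device. Holes were allowed in the Neumann problem by Bucur and Henrot \cite{BH19} in Euclidean space and by Freitas and Laugesen \cite{FL22} in hyperbolic space. Those arguments use isometric reflections, which a general surface does not possess.

\section{\bf The constant curvature disk}\label{sec:model}

Fix $K\in\R$ and $m>0$ with $Km\le2\pi$, and fix $\beta\in[-2\pi,0]$. Identify $D_K(m)$ conformally with the unit disk $\D$, center to center, and write $\zeta=e^{-t+i\phi}$ with $t\ge0$. The area $A(t)$ of the subdisk $\{|\zeta|<e^{-t}\}$ is determined by
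\begin{equation}\label{eq:A}
\frac{A(t)}{4\pi-KA(t)}=e^{-2t}\,\frac{m}{4\pi-Km},
\end{equation}
as one sees from stereographic coordinates. Equivalently, $-2\pi A'=L_K(A)^2$ and $A(0)=m$. The metric is
\begin{equation}\label{eq:modelmetric}
\frac{L_K(A(t))^2}{4\pi^2}\,(dt^2+d\phi^2).
\end{equation}
Put $\lambda_*=\lambda_2(D_K(m),\beta/L_K(m))$.

\begin{proposition}[Form of the eigenfunction; Langford and Laugesen {\cite[Theorem 3.1, set $I$]{LL25}}]\label{pr:model}
The eigenvalue $\lambda_*$ has an eigenfunction $f(t)e^{i\phi}$, smooth on the closed disk, with $f>0$ on $[0,\infty)$ and $f(\infty)=0$. Moreover $f'<0$ on $(0,\infty)$, with at most one exceptional point.
\end{proposition}

The Dirichlet integral and squared $L^2$ norm of this eigenfunction are
\[
E_*=2\pi\int_0^\infty(f'^2+f^2)\,dt,\qquad M_*=f(0)^2m+\int_0^\infty(f^2)'A\,dt .
\]
Its Rayleigh quotient equals $\lambda_*$. Since $f'^2+f^2\ge-2ff'$, we obtain
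\begin{equation}\label{eq:model}
\lambda_*M_*=E_*+\beta f(0)^2\ge(2\pi+\beta)f(0)^2 .
\end{equation}
Hence $\lambda_*\ge0$, and $\lambda_*>0$ when $\beta>-2\pi$.

\section{\bf Slit mappings whose zero may enter a hole}\label{sec:slit}

This section uses only the conformal structure of the membrane.

\begin{proposition}[A closed disk of slit mappings]\label{pr:slit}
For each membrane $\Omega$ there are functions $F_p$, indexed by $p\in\overline\D$, that are holomorphic in $\Omega$ and continuous on $\overline\Omega$ and have the following properties.
\begin{itemize}
\item[(i)] For each $z\in\Omega$, the value $F_p(z)$ is continuous in $p$. If $|p|=1$ then $F_p\equiv-p$.
\item[(ii)] $F_p$ has at most one zero. Its modulus equals $1$ on the outer boundary curve and equals a positive constant on each inner one.
\item[(iii)] Suppose $\psi=-\log|F_p/F_q|$ is nonconstant. For almost every $t\in\R$, the set $\{\psi=t\}$ is a finite, possibly empty, union of disjoint smooth Jordan curves in $\Omega$, and
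\begin{equation}\label{eq:flux}
\int_{\{\psi=t\}}|\nabla\psi|\,ds\le2\pi .
\end{equation}
If $|q|=1$ then $\psi\ge0$.
\item[(iv)] Suppose $F_p$ has a zero. Then $|F_p|<1$ on each inner boundary curve, and if there are no such curves then $F_p$ maps $\Omega$ conformally onto $\D$.
\end{itemize}
\end{proposition}

The nonconstant members of the family are the classical maps onto disks and annuli with circular slits \cite[Chapter VII]{N52}. We construct them directly, because what matters is how they fit together.

\begin{proof}
By Koebe's theorem, $\Omega$ is conformally equivalent to a domain
\[
U=\D\setminus(C_1\cup\dots\cup C_N),
\]
where $N\ge0$ and the $C_j$ are disjoint closed disks in $\D$. The equivalence extends to a homeomorphism of the closures, and we may take the outer curve to correspond to the unit circle \cite[Chapter 15]{C95}. Properties (i)--(iv) are conformally invariant, so we work on $U$. Let $\nu$ be its outward normal.

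\smallskip
Step 1: the modulus. Let $\eta_j$ be the continuous function on $\overline\D$ that is harmonic in $U$, equals $1$ on $C_j$, and vanishes on the other disks and on $\partial\D$. The matrix
\[
P_{ij}=\int_U\nabla\eta_i\cdot\nabla\eta_j\,dA=\int_{\partial C_i}\partial_\nu\eta_j\,ds
\]
is symmetric and positive definite. For $p\in U$ let $G(\cdot,p)$ be the Dirichlet Green function of $U$ with singularity $-\log|z-p|$, and for $p\in\overline\D\setminus U$ put $G(\cdot,p)=0$. Define
\[
\psi_p(z)=G(z,p)+2\pi\sum_{i,j=1}^N(P^{-1})_{ij}\,\eta_i(p)\,\eta_j(z),\qquad p\in\overline\D .
\]
This function vanishes on $\partial\D$ and is constant on each $\partial C_j$, and so it continues harmonically across $\partial U$. We claim
\begin{equation}\label{eq:period}
\int_{\partial C_j}\partial_\nu\psi_p\,ds=2\pi\,\one_{C_j}(p).
\end{equation}
Indeed, the double sum contributes $2\pi\eta_j(p)$. If $p\in U$ then the Green function contributes $-2\pi\eta_j(p)$, by Green's representation formula. If $p\notin U$ then it contributes nothing, and $\eta_j(p)=\one_{C_j}(p)$.

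\smallskip
Step 2: the holomorphic function. Let $b_p(z)=(z-p)/(1-\overline pz)$. This function is continuous in $(z,p)\in\D\times\overline\D$ and equals $-p$ when $|p|=1$. The function
\[
h_p=\psi_p+\log|b_p|
\]
is harmonic throughout $U$, since the singularities cancel when $p\in U$. Across a circle slightly larger than $\partial C_j$, the flux of $\log|b_p|$ toward $C_j$ is $-2\pi\one_{C_j}(p)$. By \eqref{eq:period}, then, $h_p$ has zero flux around every hole. Hence $h_p=\operatorname{Re}H_p$ for a single-valued holomorphic function $H_p$ on $U$, which we normalize to be real at some fixed point of $U$. Set
\[
F_p=b_p\,e^{-H_p},\qquad\text{so that}\qquad|F_p|=e^{-\psi_p}.
\]
Because $\psi_p$ continues harmonically across $\partial U$, the function $F_p$ continues holomorphically there, without zeros. Property (ii) follows.

\smallskip
Step 3: continuity. The function $h_p(z)$ is continuous on $U\times\overline\D$. This uses that $G(z,p)+\log|z-p|$ is continuous on $U\times U$, and that $G(z,p)=G(p,z)\to0$ as $p\to\partial U$, locally uniformly in $z\in U$. Locally uniform convergence of harmonic functions passes to their gradients and hence to their normalized conjugates. Thus $F_p(z)$ is continuous in $p$. When $|p|=1$ we have $\psi_p=h_p=H_p=0$, and so $F_p\equiv-p$. This proves (i).

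\smallskip
Step 4: level curves. Extend $\psi=\psi_p-\psi_q$ to $\overline\D$ by its constant boundary value on each $C_j$. The extension is continuous with values in $[-\infty,\infty]$ and vanishes on $\partial\D$. Let $t>0$ be neither a critical value of $\psi$ in $U\setminus\{p,q\}$ nor one of its values on the $C_j$. This excludes only countably many $t$. Then $\{\psi=t\}$ is a compact smooth $1$-manifold in $U$, and it is the boundary of $S=\{\psi>t\}$. Each $C_j$ lies in $S$ or is disjoint from it. The divergence theorem on $S\cap U$, together with \eqref{eq:period}, gives
\begin{equation}\label{eq:exactflux}
\int_{\{\psi=t\}}|\nabla\psi|\,ds=2\pi\big(\one_S(p)-\one_S(q)\big)\le2\pi .
\end{equation}
Negative levels are treated by exchanging $p$ and $q$. If $|q|=1$ then $q\notin\{\psi<-t\}$, so the exchanged formula shows $\{\psi=-t\}$ is empty for almost every $t>0$. Hence $\psi\ge0$. This proves (iii).

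Finally, $F_p$ has a zero only when $p\in U$. If the nonnegative function $\psi_p$ then vanished on some $\partial C_j$, Hopf's lemma would give $\partial_\nu\psi_p<0$ there, contradicting \eqref{eq:period}. If $N=0$ then $h_p=0$ and $F_p=b_p$. This proves (iv).
\end{proof}

\section{\bf Isoperimetry controls the area inside the level curves}\label{sec:area}

The curvature bound enters only through the following classical result.

\begin{lemma}[Bol's inequality \cite{Bol41}; see {\cite[\S2]{BZ88}}]\label{le:bol}
If $\Sigma$ has curvature $\le K$, then the area $b$ and perimeter $\ell$ of each relatively compact Lipschitz Jordan domain in $\Sigma$ satisfy $\ell^2\ge b(4\pi-Kb)$.
\end{lemma}

We combine it with the identity
\begin{equation}\label{eq:diff}
L_K(b)^2-L_K(B)^2=(b-B)\big(4\pi-K(b+B)\big),
\end{equation}
which is the source of hypothesis \eqref{eq:hyp}.

\begin{lemma}[Decay of area]\label{le:area}
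Suppose $\Sigma$ has curvature $\le K$ and the membrane $\Omega$ satisfies \eqref{eq:hyp}. Let $\psi=-\log|F_p/F_q|$ be nonconstant, and put
\[
B(t)=\big|\{z\in\Omega:\psi(z)>t\}\big|,\qquad\ell(t)=\int_{\{\psi=t\}}\sqrt\omega\,ds .
\]
Then $B$ is absolutely continuous on $[0,\infty)$, and for almost every $t>0$,
\begin{equation}\label{eq:decay}
-2\pi B'(t)\ge\ell(t)^2\ge L_K(B(t))^2 .
\end{equation}
For such $t$, equality in the first inequality implies $\sqrt\omega=\ell(t)|\nabla\psi|/2\pi$ on $\{\psi=t\}$. The second inequality is strict if $B(t)<|\Omega|$ and $\psi>t$ on some inner boundary curve.
\end{lemma}

\begin{proof}
The critical points of $\psi$ are isolated, so by the coarea formula $B$ is absolutely continuous with
\[
-B'(t)=\int_{\{\psi=t\}}\frac{\omega}{|\nabla\psi|}\,ds\qquad\text{for almost every }t .
\]
Cauchy--Schwarz and \eqref{eq:flux} give the first inequality and its equality condition.

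For the second, take $t>0$ as in Step 4 above and extend $\psi$ by constants over the holes of $\Omega$. The set $S=\{z\in\hO:\psi(z)>t\}$ is relatively compact in $\hO$ and is bounded by the curves making up $\{\psi=t\}$. The outermost of these curves enclose disjoint Jordan domains in $\hO$ whose union contains $S$. Let their areas be $b_1,b_2,\dots$, with sum $b$. Then
\[
B(t)\le|S|\le b\le|\hO| .
\]
The function $L_K$ is subadditive, because $L_K(x)/x$ decreases. Bol's inequality therefore gives
\[
\ell(t)\ge\sum_iL_K(b_i)\ge L_K(b).
\]
By \eqref{eq:diff} and \eqref{eq:hyp}, we have $L_K(b)\ge L_K(B(t))$. If $S$ contains a hole and $B(t)<|\Omega|$, then both factors on the right of \eqref{eq:diff} are positive.
\end{proof}

\section{\bf Proof of Theorems~\ref{th:second} and \ref{th:third} --- one disk and two disks}\label{sec:proof}

We prove the two theorems together, taking $k=1$ for Theorem~\ref{th:second} and $k=2$ for Theorem~\ref{th:third}. In both cases $|\Omega|=km$, hypothesis \eqref{eq:hyp} holds, and $Km\le2\pi$. Let $f,E_*,M_*,\lambda_*$ be as in Section~\ref{sec:model}, and put $\alpha=k\beta/L_\Omega\le0$. The goal is to show $\lambda_{k+1}(\Omega,\alpha)\le\lambda_*$.

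\subsection*{Choosing the trial function}
Extend the model eigenfunction to the Riemann sphere by reflection in the unit circle:
\[
\Psi(\zeta)=f\big(\big|\log|\zeta|\big|\big)\frac{\zeta}{|\zeta|},\qquad\Psi(0)=\Psi(\infty)=0 .
\]
This function is Lipschitz on the sphere, and $\Psi(c\zeta)=c\Psi(\zeta)$ when $|c|=1$. For $p,q\in\overline\D$ let
\[
\Phi_{p,q}=\Psi(F_p/F_q).
\]
Take real orthonormal eigenfunctions $u_1,\dots,u_k$ for the first $k$ eigenvalues of $\Omega$, with $u_1>0$, and define
\[
W_j(p,q)=\int_\Omega\Phi_{p,q}\,u_j\,\omega\,dA,\qquad 1\le j\le k .
\]
Proposition~\ref{pr:slit}(i),(ii) and dominated convergence show that $W_j$ is continuous on $\overline\D\times\overline\D$. Also
\begin{equation}\label{eq:equiv}
W_j(p,q)=p\,W_j(1,q)\ \text{ if }|p|=1,\qquad W_j(p,q)=\overline q\,W_j(p,1)\ \text{ if }|q|=1 .
\end{equation}

When $k=1$, fix $q=-1$, so that $F_q\equiv1$. On the unit circle, $W_1(p,-1)$ equals $-p\,f(0)\int_\Omega u_1\omega\,dA$, which has winding number $1$. Hence $W_1(p,-1)=0$ for some $p\in\D$. When $k=2$, Lemma~\ref{le:zero} supplies $(p,q)$ with $W_1(p,q)=W_2(p,q)=0$.

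With these choices, write $\Phi=\Phi_{p,q}$ and $\psi=-\log|F_p/F_q|$. Then $\Phi$ is orthogonal to $u_1,\dots,u_k$. The function $\psi$ is nonconstant, since otherwise $\Phi$ would be a nonzero constant and could not be orthogonal to $u_1$. When $k=1$ we have $\psi\ge0$, by Proposition~\ref{pr:slit}(iii).

\subsection*{Estimating the numerator}
Away from its zero and pole, write $F_p/F_q=e^{-\psi+i\theta}$ locally. The gradients of $\psi$ and $\theta$ are perpendicular and of equal length, and $\Phi=f(|\psi|)e^{i\theta}$. The coarea formula and \eqref{eq:flux} yield
\begin{equation}\label{eq:energy}
\int_\Omega|\nabla\Phi|^2\,dA=\int_\R\big(f'(|t|)^2+f(|t|)^2\big)\int_{\{\psi=t\}}|\nabla\psi|\,ds\,dt\le kE_* ,
\end{equation}
where for $k=1$ only positive $t$ contribute.

Thus the bounded, locally Lipschitz function $\Phi$ belongs to $H^1(\Omega)$. It is continuous on $\overline\Omega$, with $|\Phi|=f(0)$ on the outer curve. Since $\alpha\le0$, the inner curves may be discarded:
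\begin{equation}\label{eq:bdry}
\alpha\int_{\partial\Omega}|\Phi|^2\sqrt\omega\,ds\le\alpha L_\Omega f(0)^2=k\beta f(0)^2 .
\end{equation}

\subsection*{Estimating the denominator}
Lemma~\ref{le:area} applies to $\psi$ and, after exchanging $p$ and $q$, to $-\psi$. Call the resulting area functions $B_+$ and $B_-$, and let
\[
\overline B=(B_++B_-)/k,\qquad\text{so that}\qquad\overline B(0)=m .
\]
If $k=1$ then $B_-=0$. If $k=2$ then $K\le0$, and so $L_K(x)^2=4\pi x-Kx^2$ is convex. In either case,
\begin{equation}\label{eq:avg}
-2\pi\overline B{}'\ge\frac{L_K(B_+)^2+L_K(B_-)^2}{k}\ge L_K(\overline B)^2\qquad\text{almost everywhere.}
\end{equation}
It follows that
\[
\frac{d}{dt}\left(\frac{e^{2t}\,\overline B}{4\pi-K\overline B}\right)=\frac{2e^{2t}\big(L_K(\overline B)^2+2\pi\overline B{}'\big)}{(4\pi-K\overline B)^2}\le0 .
\]
Comparison with \eqref{eq:A} gives $\overline B\le A$ on $[0,\infty)$. Now write $f(|\psi|)^2=f(0)^2+\int_0^{|\psi|}(f^2)'\,dt$ and integrate over $\Omega$. Since $(f^2)'\le0$, we find
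\begin{equation}\label{eq:mass}
\int_\Omega|\Phi|^2\,\omega\,dA=k\Big(f(0)^2m+\int_0^\infty(f^2)'\,\overline B\,dt\Big)\ge kM_* .
\end{equation}

\subsection*{Comparing the eigenvalues}
Apply the variational principle to the real and imaginary parts of $\Phi$ and add. By \eqref{eq:energy}, \eqref{eq:bdry}, \eqref{eq:model} and \eqref{eq:mass},
\begin{equation}\label{eq:chain}
\lambda_{k+1}(\Omega,\alpha)\int_\Omega|\Phi|^2\omega\,dA\le k\big(E_*+\beta f(0)^2\big)=k\lambda_*M_*\le\lambda_*\int_\Omega|\Phi|^2\omega\,dA ,
\end{equation}
where the last step uses $\lambda_*\ge0$. Therefore $\lambda_{k+1}(\Omega,\alpha)\le\lambda_*$.

\subsection*{The equality case}
Suppose $\beta>-2\pi$ and $\lambda_{k+1}(\Omega,\alpha)=\lambda_*$. Then $\lambda_*>0$, and \eqref{eq:chain} forces equality in \eqref{eq:energy} and \eqref{eq:mass}. Since $f'<0$ almost everywhere, we get $\overline B\equiv A$. Hence equality holds almost everywhere in \eqref{eq:avg}, and therefore in \eqref{eq:decay} for both $B_+$ and $B_-$. By Lemma~\ref{le:area},
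\begin{equation}\label{eq:rigid}
\omega=\frac{L_K\big(B_\pm(|\psi|)\big)^2}{4\pi^2}\,|\nabla\psi|^2
\end{equation}
on almost every level curve in $\{0<\pm\psi<\infty\}$. These curves are dense in that set, because $\psi$ is an open map. So \eqref{eq:rigid} holds on the whole set by continuity.

Let $k=1$. Then $B_+=A>0$, so $\psi$ is unbounded and $F_p$ has a zero. If $\Omega$ had a hole, then $\psi$ would be positive on its boundary by Proposition~\ref{pr:slit}(iv). Since $B_+(t)=A(t)<|\Omega|$, the second inequality in \eqref{eq:decay} would be strict for almost all small $t>0$, which is impossible. Hence there are no holes, and $F_p$ maps $\Omega$ conformally onto $\D$. Formulas \eqref{eq:modelmetric} and \eqref{eq:rigid} say that this map is an isometry onto $D_K(m)$. Conversely, isometric membranes give equality.

Let $k=2$. Equality in \eqref{eq:energy} requires $\psi$ to take both signs, and so $B_\pm(0)>0$. The zero set of $\psi$ in $\Omega$ is nonempty and has no isolated points, so it contains a point where $\nabla\psi\ne0$. Near that point, $\omega/|\nabla\psi|^2$ is a smooth function of the coordinates $(\psi,\theta)$. On the other hand, $-2\pi B_\pm'=L_K(B_\pm)^2$ and $K\le0$, so both functions $L_K(B_\pm(t))^2$ have strictly negative derivative at $t=0$. By \eqref{eq:rigid}, the one-sided $\psi$-derivatives of $\omega/|\nabla\psi|^2$ at $\psi=0$ have opposite signs. This contradiction proves strictness in Theorem~\ref{th:third}.

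\subsection*{The reciprocal sum}
Let $k=1$ and $\beta=0$, and write $\Phi=\varphi_1+i\varphi_2$. Using the dot product without complex conjugation,
\[
\int_\Omega\nabla\Phi\cdot\nabla\Phi\,dA=\int_0^\infty(f'^2-f^2)\int_{\{\psi=t\}}e^{2i\theta}|\nabla\psi|\,ds\,dt=0,
\]
because $|\nabla\psi|\,ds=\pm d\theta$ on each closed level curve and $e^{2i\theta}$ is single-valued. Thus $\varphi_1$ and $\varphi_2$ are orthogonal for the Dirichlet integral and have equal energies $E/2$, where $0<E\le E_*$.

Both functions have mean zero. Expand $\sqrt{2/E}\,\varphi_1$ and $\sqrt{2/E}\,\varphi_2$ in the nonconstant Neumann eigenfunctions, normalized to have Dirichlet integral $1$, and let $c_j$ be the sum of the squares of their $j$th coefficients. Then $0\le c_j\le1$ by Bessel's inequality, and $\sum_{j\ge2}c_j=2$. Hence
\[
\frac1{\lambda_2(\Omega,0)}+\frac1{\lambda_3(\Omega,0)}\ge\sum_{j\ge2}\frac{c_j}{\lambda_j(\Omega,0)}=\frac2E\int_\Omega|\Phi|^2\omega\,dA\ge\frac{2M_*}{E_*}=\frac2{\lambda_*}.
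\]
This completes the proof of Theorems~\ref{th:second} and \ref{th:third}.

\subsection*{Proof of Corollary~\ref{co:fixed}}
Bol's inequality, \eqref{eq:diff} and \eqref{eq:hyp} give $L_\Omega\ge L_K(|\hO|)\ge L_K(m)$. The number $\beta=\alpha L_K(m)$ lies in $[-2\pi,0]$ and therefore satisfies $\alpha\le\beta/L_\Omega$. Eigenvalues increase with the Robin parameter, so the corollary follows from Theorem~\ref{th:second}.

\section{\bf Proof of Theorem~\ref{th:high} --- failure in higher dimensions}\label{sec:high}

We first construct boxes $Q$ in Cartan--Hadamard manifolds $(X,g)$ that have very large volume relative to their diameter and their second Neumann eigenvalue. Then we rescale and lower the curvature.

\subsection*{A two-ply slab, for $n\ge3$}
The slab has two thin, heavy layers. The upper one is stiff in the $x$-direction and the lower one in the $y$-direction.

Let $M\ge1$ and $\delta=1/(4M)$. Choose a smooth convex function $b\ge1$ on $\R$ with $b=1$ on $(-\infty,0]$ and $\int_0^\delta b\,dz=M$. For instance, take $b=1+c\chi$ for a suitable $c>0$, where $\chi$ is smooth and convex, vanishes for $z\le0$ and is positive for $z>0$. Let $a(z)=b(-z)$, and equip $X=\R^3\times\R^{n-3}$ with the metric
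\[
g=dz^2+a(z)^2dx^2+b(z)^2dy^2+|dw|^2 .
\]
It is complete, since it dominates the Euclidean metric. Its curvature operator is diagonal in the coordinate frame. The entries for the $zx$, $zy$ and $xy$ planes are
\[
-\frac{a''}{a}\le0,\qquad-\frac{b''}{b}\le0,\qquad-\frac{a'b'}{ab}=0,
\]
and the other entries vanish. The $xy$ entry is zero because $a'=0$ for $z\ge0$ and $b'=0$ for $z\le0$. Thus $(X,g)$ is a Cartan--Hadamard manifold.

Let $Q$ be the box where $|z|<\delta$ and $x,y,w_i\in(0,1)$. The volume density is $J(z)=b(|z|)\ge1$, so $\operatorname{vol}_gQ=2M$. Every point of $Q$ lies within distance $\delta$ of the flat unit cube at $z=0$, so $\operatorname{diam}Q\le\sqrt n+1$. The hypersurfaces carrying the side faces are totally geodesic, being fixed by isometric reflections. The hypersurfaces $z=\pm\delta$ have nonnegative second fundamental form with respect to the outward normal. Hence $Q$ is an intersection of convex half-spaces.

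We claim that
\begin{equation}\label{eq:slab}
\lambda_2(Q,0)\ge1 .
\end{equation}
Expansion in cosines of $x,y,w$ reduces the Rayleigh quotient to
\[
\frac{\int_{-\delta}^\delta(v'^2+Yv^2)J\,dz}{\int_{-\delta}^\delta v^2J\,dz},\qquad Y=\pi^2\Big(\frac{j_1^2}{a^2}+\frac{j_2^2}{b^2}+j_3^2+\dots+j_{n-1}^2\Big),
\]
with integers $j_i\ge0$. Write $e=\int_{-\delta}^\delta v'^2J\,dz$. Since $J\ge1$, any two values of $v$ differ by at most $\sqrt{2\delta e}$.

If every $j_i$ is zero and $v$ is orthogonal to the constants, then $v$ vanishes somewhere, and so $\int v^2J\,dz\le4M\delta e=e$. If some $j_i$ is nonzero, then $Y\ge\pi^2$ on at least one half of the interval, which by symmetry we may take to be $(0,\delta)$. From $v(-z)^2\le2v(z)^2+4\delta e$ and the evenness of $J$ we get
\[
\int_{-\delta}^\delta v^2J\,dz\le3\int_0^\delta v^2J\,dz+4M\delta e\le\int_{-\delta}^\delta(Yv^2+v'^2)J\,dz .
\]
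This proves \eqref{eq:slab}.

\subsection*{A thick box, for $n\ge4$}
The slab has too much boundary area to withstand a negative Robin parameter. For case (b) we instead thicken a box in the group $\mathrm{Sol}$, which sits as a hypersurface in $\HH^2\times\HH^2$. That these spaces contain highly connected sets is known from coarse geometry: see Benjamini, Schramm and Tim\'ar \cite{BST12} for products of trees, and Hume, Mackay and Tessera \cite{HMT22} for Lie groups. We verify the required estimates directly.

Let $X=\HH^2\times\HH^2\times\R^{n-4}$, with metric
\[
g=ds^2+e^{2s}dx^2+dt^2+e^{2t}dy^2+|dw|^2 .
\]
Given $T\ge1$, put $\tau=s+t-T$, and let $Q$ be the box where $0<s<T$ and $\tau,x,y,w_i\in(0,1)$. On $Q$ one has $g_0/9\le g\le9g_0$, where
\[
g_0=ds^2+d\tau^2+e^{2s}dx^2+e^{2(T-s)}dy^2+|dw|^2 .
\]
The volume density of $g_0$ is the constant $e^T$, so the $g_0$-volume of $Q$ is $Te^T$. Its $g_0$-diameter is at most $3T+n$, since one may change $x$ while at $s=0$ and change $y$ while at $s=T$.

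Expansion in cosines of $\tau,x,y,w$ reduces the Neumann energy for $g_0$ to $\int_0^T(v'^2+Yv^2)\,ds$, with $Y\ge0$. For the constant mode $Y=0$, and the first positive eigenvalue is $\pi^2/T^2$. For every other mode, $Y\ge\pi^2e^{-2}\ge1$ on $(0,1)$ or on $(T-1,T)$. Averaging the inequality $v(s)^2\le2v(s')^2+2T\int_0^T v'^2$ over $s'$ in that unit interval gives $v(s)^2\le2T\int_0^T(v'^2+Yv^2)$. Hence, with all integrals and gradients taken in $g_0$,
\begin{equation}\label{eq:poinc}
\int_Qu^2\le2T^2\int_Q|\nabla u|^2\qquad\text{whenever }\int_Qu=0 .
\end{equation}

Each coordinate segment joining opposite faces has $g_0$-length at least $1$, and the transverse area element is constant along it. Apply the inequality $v(0)^2\le\int_0^1(2v^2+v'^2)$ in arclength at both ends of these segments. Summing over the $2n$ faces and using \eqref{eq:poinc}, we obtain for the same $u$ that
\begin{equation}\label{eq:trace}
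\int_{\partial Q}u^2\le4n\int_Q(u^2+|\nabla u|^2)\le12nT^2\int_Q|\nabla u|^2 .
\end{equation}

\subsection*{Adjusting the volume and curvature}
In either construction, fix $o\in Q$ and let $r$ be the $g$-distance from $o$. By Lemma~\ref{le:lower} applied to $\e^2g$, the metric
\[
g_\e=\frac{\e^2g}{(1+K\e^2r^2/4)^2}
\]
makes $\{1+K\e^2r^2/4>0\}$ a Cartan--Hadamard manifold with curvature $\le K$.

Let $\e_0=(V/\operatorname{vol}_gQ)^{1/n}$. As $M\to\infty$ or $T\to\infty$, we have $\e_0\operatorname{diam}Q\to0$. So for large $M$ or $T$ and all $\e\le\e_0$, the closure of $Q$ lies in this manifold and $\e^2g\le g_\e\le2\e^2g$ there. The $g_\e$-volume of $Q$ is continuous in $\e$, tends to $0$ with $\e$, and is at least $V$ when $\e=\e_0$. Choose $\e\le\e_0$ making it equal to $V$, and let $\Omega=(Q,g_\e)$. Below, $c$ and $C$ are positive constants depending only on $n$.

In case (a), take the slab. It remains convex by Lemma~\ref{le:lower}. Comparison of Rayleigh quotients with \eqref{eq:slab} gives
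\[
\lambda_2(\Omega,\alpha)\ge\lambda_2(\Omega,0)\ge c\,\e^{-2}\ge c\,(2M/V)^{2/n}\longrightarrow\infty\qquad\text{as }M\to\infty .
\]

In case (b), take the thick box. Let $u$ have $g_0$-mean zero and $g_0$-energy $1$. By \eqref{eq:poinc} and \eqref{eq:trace}, its integrals in the metric $g_\e$ satisfy
\[
\int_\Omega|\nabla u|^2\ge c\,\e^{n-2},\qquad\int_{\partial\Omega}u^2\le C\e^{n-1}T^2,\qquad\int_\Omega u^2\le C\e^nT^2 .
\]
Here $\e\le C(Ve^{-T})^{1/n}$, and so $\e T^2\to0$. The mean zero functions form a subspace of codimension one. Hence the max--min principle yields, for large $T$,
\[
\lambda_2(\Omega,\alpha)\ge\frac{c-C|\alpha|\,\e T^2}{C\e^2T^2}\longrightarrow\infty\qquad\text{as }T\to\infty .
\]
Theorem~\ref{th:high} is proved.

\appendix

\section{\bf A lemma giving two orthogonality conditions}

Degree arguments play the corresponding role in \cite{BH19,FL22,GNP09}. For the present family, a characteristic class is convenient.

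\begin{lemma}\label{le:zero}
Any two continuous functions $W_1,W_2:\overline\D\times\overline\D\to\C$ satisfying \eqref{eq:equiv} have a common zero.
\end{lemma}

\begin{proof}
Collapse the boundary of $\overline\D$ to a point to obtain a sphere $S^2$. Form a complex line bundle $\mathcal L$ over this sphere from $\overline\D\times\C$ by identifying $(p,pv)$ with $(1,v)$ whenever $|p|=1$. Its sections are the continuous functions $w$ with $w(p)=p\,w(1)$ on the unit circle. The section $w(p)=p$ has a single transverse zero, so $c_1(\mathcal L)$ generates $H^2(S^2;\mathbb Z)$.

Let $\mathcal L_1,\mathcal L_2$ be the pullbacks of $\mathcal L$ from the two factors of $S^2\times S^2$, with Chern classes $x_1,x_2$. Condition \eqref{eq:equiv} says that each $W_j$ is a section of $\mathcal N=\mathcal L_1\otimes\mathcal L_2^{-1}$. The Euler class of $\mathcal N\oplus\mathcal N$ is
\[
(x_1-x_2)^2=-2x_1x_2\ne0\qquad\text{in }H^4(S^2\times S^2;\mathbb Z).
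\]
A bundle with a nowhere vanishing section has zero Euler class \cite[\S9]{MS74}. Hence the section $(W_1,W_2)$ vanishes somewhere.
\end{proof}

\section{\bf A lemma lowering the curvature}

The construction of the Poincar\'e ball from Euclidean space can be carried out in any Cartan--Hadamard manifold.

\begin{lemma}\label{le:lower}
Let $(X,g)$ be a Cartan--Hadamard manifold and $r$ the distance from a point $o$. Let $K\le0$ and $\rho=1+Kr^2/4$. Then $X'=\{\rho>0\}$ with the metric $\rho^{-2}g$ is a Cartan--Hadamard manifold of sectional curvature $\le K$. If $H\subset X$ is a smoothly bounded convex domain containing $o$, then $H\cap X'$ is convex in the new metric.
\end{lemma}

\begin{proof}
We may suppose $K<0$. Then $X'$ is a geodesic ball, so it is diffeomorphic to $\R^n$. The new metric is complete because $\int dr/\rho$ diverges at the boundary. Put $\varphi=-\log\rho$. The Hessian comparison $\nabla^2(r^2)\ge2g$ gives
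\[
\nabla^2\varphi-d\varphi\otimes d\varphi=-\frac{\nabla^2\rho}{\rho}\ge-\frac{K}{2\rho}\,g,\qquad|\nabla\varphi|^2=\frac{K^2r^2}{4\rho^2}.
\]
For a plane with $g$-orthonormal basis $e_1,e_2$ and $g$-curvature $\kappa\le0$, the new sectional curvature is
\[
\rho^2\Big(\kappa-\sum_{i=1}^2(\nabla^2\varphi-d\varphi\otimes d\varphi)(e_i,e_i)-|\nabla\varphi|^2\Big)\le K\rho-\frac{K^2r^2}{4}=K .
\]

Convexity of $H$ implies $\partial_\nu r>0$ on $\partial H$, and so $\partial_\nu\varphi>0$ on $\partial H\cap X'$. The new second fundamental form $e^\varphi(\mathrm{II}+(\partial_\nu\varphi)g)$ is therefore positive. The set $H\cap X'$ is connected, being star-shaped about $o$, and a connected domain with locally convex boundary in a Cartan--Hadamard manifold is convex.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB95} M. S. Ashbaugh and R. D. Benguria, \emph{Sharp upper bound to the first nonzero Neumann eigenvalue for bounded domains in spaces of constant curvature}, J. London Math. Soc. (2) 52 (1995), 402--416.

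\bibitem{B72} C. Bandle, \emph{Isoperimetric inequality for some eigenvalues of an inhomogeneous, free membrane}, SIAM J. Appl. Math. 22 (1972), 142--147.

\bibitem{B80} C. Bandle, \emph{Isoperimetric Inequalities and Applications}, Pitman, 1980.

\bibitem{BST12} I. Benjamini, O. Schramm and \'A. Tim\'ar, \emph{On the separation profile of infinite graphs}, Groups Geom. Dyn. 6 (2012), 639--658.

\bibitem{Bol41} G. Bol, \emph{Isoperimetrische Ungleichungen f\"ur Bereiche auf Fl\"achen}, Jber. Deutsch. Math.-Verein. 51 (1941), 219--257.

\bibitem{BH19} D. Bucur and A. Henrot, \emph{Maximization of the second non-trivial Neumann eigenvalue}, Acta Math. 222 (2019), 337--361.

\bibitem{BLMN} D. Bucur, R. S. Laugesen, E. Martinet and M. Nahon, \emph{Spherical caps do not always maximize Neumann eigenvalues on the sphere}, arXiv:2503.15385.

\bibitem{BMN} D. Bucur, E. Martinet and M. Nahon, \emph{Sharp inequalities for Neumann eigenvalues on the sphere}, J. Differential Geom. (2025).

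\bibitem{BZ88} Yu. D. Burago and V. A. Zalgaller, \emph{Geometric Inequalities}, Springer, 1988.

\bibitem{C80} I. Chavel, \emph{Lowest-eigenvalue inequalities}, Proc. Sympos. Pure Math. 36, Amer. Math. Soc., 1980, 79--89.

\bibitem{C95} J. B. Conway, \emph{Functions of One Complex Variable II}, Springer, 1995.

\bibitem{FL20} P. Freitas and R. S. Laugesen, \emph{From Steklov to Neumann and beyond, via Robin: the Szeg\H{o} way}, Canad. J. Math. 72 (2020), 1024--1043.

\bibitem{FL21} P. Freitas and R. S. Laugesen, \emph{From Neumann to Steklov and beyond, via Robin: the Weinberger way}, Amer. J. Math. 143 (2021), 969--994.

\bibitem{FL22} P. Freitas and R. S. Laugesen, \emph{Two balls maximize the third Neumann eigenvalue in hyperbolic space}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 23 (2022), 1325--1355.

\bibitem{GL21} A. Girouard and R. S. Laugesen, \emph{Robin spectrum: two disks maximize the third eigenvalue}, Indiana Univ. Math. J. 70 (2021), 2711--2742.

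\bibitem{GNP09} A. Girouard, N. Nadirashvili and I. Polterovich, \emph{Maximization of the second positive Neumann eigenvalue for planar domains}, J. Differential Geom. 83 (2009), 637--661.

\bibitem{HMT22} D. Hume, J. M. Mackay and R. Tessera, \emph{Poincar\'e profiles of Lie groups and a coarse geometric dichotomy}, Geom. Funct. Anal. 32 (2022), 1063--1133.

\bibitem{LL23} J. J. Langford and R. S. Laugesen, \emph{Maximizers beyond the hemisphere for the second Neumann eigenvalue}, Math. Ann. 386 (2023), 2255--2281.

\bibitem{LL25} J. J. Langford and R. S. Laugesen, \emph{Maximizing the second Robin eigenvalue of simply connected curved membranes}, arXiv:2305.11090.

\bibitem{LWW} X. Li, K. Wang and H. Wu, \emph{On the second Robin eigenvalue of the Laplacian}, Calc. Var. Partial Differential Equations 62 (2023).

\bibitem{LLZ26} M. Liu, Z. Long and W. Zou, \emph{A sharp two-disk bound for the second positive Neumann eigenvalue under a curvature upper bound}, arXiv:2609.26609.

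\bibitem{MS74} J. W. Milnor and J. D. Stasheff, \emph{Characteristic Classes}, Princeton University Press, 1974.

\bibitem{N52} Z. Nehari, \emph{Conformal Mapping}, McGraw--Hill, 1952.

\bibitem{PS26} L. Provenzano and A. Savo, \emph{On the isoperimetric inequality for the first positive Neumann eigenvalue on the sphere}, arXiv:2603.04236.

\bibitem{S54} G. Szeg\H{o}, \emph{Inequalities for certain eigenvalues of a membrane of given area}, J. Rational Mech. Anal. 3 (1954), 343--356.

\bibitem{W19} K. Wang, \emph{An upper bound for the second Neumann eigenvalue on Riemannian manifolds}, Geom. Dedicata 201 (2019), 317--323.

\bibitem{WW26} X. Wang and Z. Wang, \emph{On the isoperimetric inequality for the third Robin eigenvalue on surfaces}, arXiv:2610.34134.

\bibitem{W56} H. F. Weinberger, \emph{An isoperimetric inequality for the $N$-dimensional free membrane problem}, J. Rational Mech. Anal. 5 (1956), 633--636.

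\bibitem{YZ26} J. You and H. Zhang, \emph{Reciprocal sums of Neumann eigenvalues in non-Euclidean space forms}, arXiv:2606.27848.

\bibitem{X1} \emph{The Szeg\H{o}--Weinberger inequality on the sphere under a half-volume constraint}, preprint, arXiv:2612.34125.

\bibitem{X2} \emph{The Szeg\H{o}--Weinberger inequality on the two-sphere for areas up to $2\pi$}, preprint, arXiv:2612.36085.

\end{thebibliography}

\end{document}
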